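# Universal Optimality for Shortest Path Trees via Predicting the Distance Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a shortest path tree of a directed graph with $n$ vertices, $m$ arcs and non-negative real arc lengths can be found with $O(m+n\log^{\varepsilon} n)$ expected comparisons, for every fixed $\varepsilon>0$. The precise bound is

$$O\!\left(m\Big(1+\frac{\log\log n}{\log(2+m/n)}\Big)^{2}\right).$$

To our knowledge, the best earlier bounds were $O(m+n\log n)$ and roughly $m\sqrt{\log n}$.

We also give a lower bound for each individual graph. Together, the two bounds show that our algorithm is universally optimal in comparisons on all graphs with at least $n\log^\varepsilon n$ useful arcs. On all graphs with at least $3n$ useful arcs it is within a factor $O((\log\log n)^2)$ of optimal. The algorithm compares only lengths of paths from the source, so its bound also holds for time-dependent networks.

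The proof rests on a dichotomy. The part of the distance order that a shortest path algorithm needs has a short description, and local searches can replace the rest. By the minimax theorem we may assume a known input distribution, under which that description can be learned at a cost governed by its length.

## 1 Introduction

Haeupler, Hladík, Rozhoň, Tarjan and Tětek [HHRTT24] determined, for every graph, the number of comparisons needed to sort its vertices by distance from a source. They left open the same question for the shortest path problem itself, in which no order is required, and described it as much more challenging.

This paper answers the question, in their comparison model and with randomization, for all but the sparsest directed graphs. If a graph has $m'\ge n\log^{\varepsilon}n$ useful arcs (arcs that lie on some simple path from the source), the answer is $\Theta(m')$. On graphs with $O(n)$ arcs, our upper bound is $O(n(\log\log n)^2)$.

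The result has two limits. It is not linear on the sparsest graphs. It also bounds comparisons and additions but not running time: the algorithm is a randomized decision tree obtained from the graph by exhaustive computation.

### 1.1 Beyond the distance order

Sorting by distance can take $\Omega(n\log n)$ comparisons. A shortest path tree, by contrast, can be written down in $O(m)$ bits and verified with $O(m)$ comparisons. The difficulty is that a search normally trusts a distance label only after learning that it is the smallest one remaining, and doing this repeatedly amounts to sorting.

Our algorithm trusts a label once it is sufficiently likely to be correct. When no label qualifies, it either makes a comparison that teaches it something about the order or starts a small local search. We show that the total amount it ever has to learn is nearly linear.

### 1.2 An illustrative example

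Let the source have one arc to each of $k$ disjoint subgraphs of equal size. Suppose that the distances in different subgraphs occupy disjoint ranges. If each subgraph has at least $\log n$ vertices, their order takes only $k\log k=O(n)$ bits, and we can afford to learn it. If they are much smaller, their order is expensive, but we do not need it, since each can be searched separately.

Now add many irrelevant arcs between the subgraphs, so that they can no longer be recognized from the graph. We keep the dichotomy by defining the subgraphs from the distance order. Take a vertex $v$ and an interval of the order that contains it.

- If many vertices of the interval are close to $v$ in the graph, they can share the cost of describing the interval.
- If few are, some small ball around $v$ is separated from the rest of the interval, and a local search suffices.

The algorithm cannot see which case holds, because most of the vertices involved may have no labels yet. This is why it works with probabilities.

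### 1.3 Roadmap

Section 2 reviews related work. Section 3 defines the graph concepts, and Section 4 defines the model and gives two general lemmas. Section 5 proves the lower bound.

Section 6 assigns to each vertex a *window* in the distance order and shows that all windows together have a short description. Section 7 presents the algorithm, *Dijkstra with prediction*, and proves it correct. Section 8 bounds its cost and proves the main results, Theorem 8.4 and Corollary 8.5. Section 9 contains final remarks.

## 2 Related Work

### 2.1 Shortest path algorithms

Dijkstra's algorithm [Dij59] with a Fibonacci heap [FT87] takes $O(m+n\log n)$ time and comparisons. Duan, Mao, Mao, Shu and Yin [DMMSY25] obtained $O(m\log^{2/3}n)$ for directed graphs. Duan, Mao, Shu and Yin [DMSY26] improved this to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$, and Grishin and Zabokritskiy [GZ26] reduced the $\log\log n$ factor for sparse graphs. None of these bounds is linear when $m=o(n\log n)$.

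Undirected graphs are better understood. Following Pettie and Ramachandran [PR05], Gholami and Hajiaghayi [GH26] reduced the term in $n$ to an iterated logarithm. Their method uses the symmetry of distances.

The closest antecedent of our dichotomy is in [DMMSY25, DMSY26], which build on [DLX18]. Those algorithms order only representatives of large connected pieces and handle small pieces by local searches. They find the pieces by exploring them again at each level of a recursion. Our pieces appear only in a description that the algorithm predicts.

### 2.2 Universal optimality

We take the comparison model, the notion of universal optimality, and the parameter $F$ below from [HHRTT24]. Lemma 5.1 adapts the dimension argument of that paper. Cai [Cai26] studies graph-by-graph optimality for computing distances.

### 2.3 Information bounds for decision trees

Charging comparisons to a decrease in uncertainty goes back to Fredman [Fre76]. Chan and Zheng [CZ22] give a recent framework of this kind. The passage from input distributions to randomized algorithms is due to Yao [Yao77].

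Showing that each step either makes progress or gains information resembles the analysis of Thompson sampling by Russo and Van Roy [RV16]. Our choice of a ball with an empty boundary is a form of ball growing [Awe85].

## 3 Shortest Paths and Other Graph Concepts

Let $G$ be a directed graph without loops, with $n\ge2$ vertices and $m$ arcs, in which every vertex is reachable from the source $s$. Logarithms have base two.

Each arc $e$ has a length $w(e)\ge 0$. For the upper bound we allow a *time-dependent network*, in which $e$ carries a strictly increasing function $f_e$ with $f_e(z)\ge z$. The length of a walk from $s$ is then obtained by applying the functions of its arcs, in order, to $0$. Ordinary lengths are the case $f_e(z)=z+w(e)$.

An arc $uv$ is *useful* if $v$ does not dominate $u$, that is, if some path from $s$ to $u$ avoids $v$. Let $m'$ be the number of useful arcs. Deleting the other arcs changes no distance.

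A *distance order* is an order of the vertices in which every $v\neq s$ has an arc from an earlier vertex. An arc is *forward* if its tail precedes its head. Let $F$ be the largest number of forward arcs in a distance order.

### 3.1 Bounding the degrees

For the upper bound we assume that $n$ exceeds a suitable constant and that $m\le n\log n$. Otherwise Dijkstra's algorithm already does $O(m)$ comparisons.

Delete the arcs entering $s$, and let $q=\lceil m/n\rceil$. Replace each vertex by a directed path of copies joined by arcs of length zero. Distribute its entering arcs among the first copies and its leaving arcs among the remaining ones, with at most $q$ original arcs per copy. The first copy of $s$ is the new source.

Every path that leaves a vertex $v\ne s$ passes through its last entering copy. The last original arcs on the tree paths to these copies therefore turn a shortest path tree of the new graph into one of $G$.

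The new graph has $N=\Theta(n)$ vertices, each incident to at most $\Delta=q+2$ arcs, and $N\Delta=O(m)$. We use this graph from now on, except in Section 5. We write $\Gamma(v,r)$ for the set of vertices within $r$ arcs of $v$, ignoring directions and lengths.

### 3.2 Instances

Order the walks from $s$ with at most $N$ arcs by length. Break ties by number of arcs and then lexicographically. This gives a strict total order $\prec$ with two properties, whenever the walks involved have at most $N$ arcs:

- $P\prec Pe$.
- If $P\prec Q$ and both end at the tail of $e$, then $Pe\prec Qe$.

An *instance* is any order with these properties. There are finitely many. One comparison of lengths decides whether $P\prec Q$.

Let $P_v$ be the least walk to $v$. It is a simple path, and its prefixes are least walks, so these paths form a shortest path tree. Define

$$\operatorname{pos}(Q)=|\{v:P_v\prec Q\}|,\qquad \operatorname{rank}(v)=\operatorname{pos}(P_v).$$

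The function $\operatorname{pos}$ is monotone, and every walk $Q$ to $v$ has $\operatorname{pos}(Q)\ge \operatorname{rank}(v)$.

### 3.3 Labels and scans

A vertex $v$ may have a *label* $\ell(v)$, which is a path to $v$. Initially only $s$ has one, the trivial path. To *scan* $u$, consider each arc $e=uv$, and set $\ell(v)\gets\ell(u)e$ if $v$ has no label or $\ell(u)e\prec\ell(v)$. A vertex may be scanned more than once.

A vertex $v$ is *finished* once it has been scanned with label $P_v$. An *item* is a vertex with a label under which it has not yet been scanned. A change of label replaces the item by a new one. No item is a finished vertex.

**Lemma 3.1.** *Labels are simple paths, and no path becomes a label twice. If $v$ is unfinished, and either $v=s$ or its parent in the shortest path tree is finished, then $v$ is an item with label $P_v$. For every unfinished $v$, some item has a label $\preceq P_v$.*

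*Proof.* The labels of a vertex decrease strictly, and every prefix of a label was once a label. Hence a walk that returns to a vertex never improves the label of that vertex. Finishing the parent of $v$ gives $v$ the label $P_v$, which is never replaced. For the last claim, take the first unfinished vertex on $P_v$. ∎

## 4 Complexity Models and Universal Optimality

In the *comparison model*, the algorithm knows the graph and pays one for each comparison of two linear functions of the arc lengths. We allow randomization, but the output must be correct for every choice of random bits.

The cost of an algorithm on $G$ is its expected number of comparisons for the worst choice of lengths. Let $\mathrm{OPT}(G)$ be the least cost of finding a shortest path tree of $G$. An algorithm is *universally optimal* on a class of graphs if its cost is $O(\mathrm{OPT}(G))$ on each $G$ in the class.

**Lemma 4.1.** *Suppose that for every distribution on instances there is a deterministic algorithm, correct on all instances, that does at most $K$ comparisons of walks in expectation. Then some randomized algorithm is always correct and does at most $K$ comparisons in expectation on each instance.*

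*Proof.* There are finitely many instances, and finitely many correct decision trees that never repeat a comparison. Apply the minimax theorem. ∎

We therefore fix a distribution on instances. The *history* of a run is the sequence of its comparison outcomes. Probabilities used by the algorithm are conditioned on the current history.

To measure what the algorithm learns, we use an *advice string*. It depends on the instance and is hidden from the algorithm. During the run it grows by pieces, each taken from a prefix-free set determined by the history and the earlier advice. The *gain* of a comparison is the mutual information between its outcome and the current advice, conditioned on the history before it.

**Lemma 4.2.** *The expected sum of the gains is at most the expected final length of the advice.*

*Proof.* Consider the entropy of the current advice given the current history. It starts at zero and is never negative. A comparison lowers it in expectation by exactly its gain. Appending a piece raises it by at most the expected length of the piece, by the source coding inequality. ∎

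We also use the following consequence of linearity of expectation. Suppose that some event occurs at most $K$ times in every run, and that each step of a certain kind causes it with conditional probability at least $p$. Then the expected number of such steps is at most $K/p$.

## 5 A Lower Bound for Shortest Path Trees

**Lemma 5.1.** $\mathrm{OPT}(G)\ge F-n+1$.

*Proof.* Let $v_1,\dots,v_n$ be a distance order with $F$ forward arcs. Give a forward arc $v_iv_j$ length $j-i$ and every other arc length $n$. Then $v_i$ has distance $i-1$, and the arcs on shortest paths are exactly the forward arcs.

Suppose that some run does fewer than $F-n+1$ comparisons and outputs a tree $T$. Consider changes to the forward lengths that vanish on the $n-1$ arcs of $T$ and preserve the difference of the two functions in each comparison. These are fewer than $F$ linear conditions, so a nonzero change exists. After negating it if necessary, it decreases some forward arc outside $T$.

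A small multiple of this change keeps all lengths positive and leaves the run unchanged. But the decreased arc now gives a path shorter than the one in $T$, a contradiction. ∎

We use the following theorem of Georgiadis and Tarjan [GT16]. The dominator tree has a preorder, called a *low-high order*, in which each $v\ne s$ has one of two properties:

- There is an arc to $v$ from its immediate dominator.
- There are arcs $uv$ and $xv$ such that $u$ precedes $v$, $x$ follows $v$, and $x$ is not a descendant of $v$.

**Theorem 5.2.** *If $m'\ge 3n$, then $\mathrm{OPT}(G)\ge m'/6$.*

*Proof.* Take a low-high order, and also the preorder obtained by reversing the children of every vertex. Ancestors precede descendants in both, and unrelated vertices appear in opposite orders. Both are therefore distance orders.

The tail of a useful arc is not a descendant of its head, so the arc is forward in at least one of the two orders. Thus $F\ge m'/2$, and Lemma 5.1 applies. ∎

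## 6 Windows in the Distance Order

Set $L=\lceil\log N\rceil$ and $\lambda=\max\{16,\lceil\sqrt\Delta\rceil\}$. Let $J$ be the least positive integer with $\lambda^J\ge L$. Define

$$M_j=\lambda^j,\qquad r_j=32M_j\qquad(0\le j\le J).$$

Then

$$J=O\Big(1+\frac{\log\log n}{\log(2+m/n)}\Big),\qquad \lambda\log\Delta=O(\Delta),\qquad \log L=O(J\Delta).$$

Let $B$ be the largest power of two less than $M_J$. Our assumptions give $L/2\le B\le 2^L$.

An *interval* $I=[\operatorname{start}(I),\operatorname{end}(I))$ always means a dyadic subinterval of $[0,2^L)$. Any two intervals are nested or disjoint. We also regard $I$ as the set of vertices whose ranks it contains.

A vertex $v\in I$ is *$j$-crowded* in $I$ if $|I\cap\Gamma(v,r_j)|\ge M_j$. Every $v\in I$ is $0$-crowded.

The *window* $I(v)$ is the largest interval containing $v$ in which $v$ fails to be $j$-crowded for some $j\le J$. The *class* of $v$ is one less than the least such $j$. Thus a vertex $v$ of class $j\in\{0,\dots,J-1\}$ satisfies

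$$|I(v)\cap\Gamma(v,r_j)|\ge M_j,\qquad |I(v)\cap\Gamma(v,r_{j+1})|<M_{j+1}.\tag{1}$$

No vertex is $J$-crowded in an interval of length $B$. Windows therefore exist, and their endpoints are multiples of $B$.

**Lemma 6.1.** *The windows and classes of all vertices can be encoded in $O(Jm)$ bits.*

*Proof.* We first choose centers. Fix $j\in\{1,\dots,J\}$. For a vertex $v$, let $K_j(v)$ be the smallest interval containing $v$ such that

$$Q_j(v)=K_j(v)\cap\Gamma(v,2r_j)$$

has at least $M_j$ vertices. Process the vertices for which $K_j(v)$ exists in non-decreasing order of its length.

If $Q_j(v)$ is disjoint from $Q_j(u)$ for every earlier $j$-center $u$, make $v$ a *$j$-center* and set $g_j(v)=v$. Otherwise let $g_j(v)$ be an earlier $j$-center whose set meets $Q_j(v)$. There are at most $N/M_j$ centers, and

$$g_j(v)\in\Gamma(v,4r_j),\qquad g_j(v)\in K_j(g_j(v))\subseteq K_j(v).\tag{2}$$

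The inclusion holds because the two intervals meet and the first is no longer than the second. Call every vertex a $0$-center.

The encoding has three parts.

1. For $j=1,\dots,J$, it gives $g_j(v)$, or says that it is undefined, for each $(j-1)$-center $v$ that has been named so far. (All $0$-centers count as named.) By (2), this takes $O((N/M_{j-1})\,r_j\log\Delta)=O(N\lambda\log\Delta)$ bits for each $j$.
2. It gives the rank of each named $J$-center. This takes at most $NL/M_J\le N$ bits.
3. For each $v$, it gives the class of $v$, the length of $I(v)$, and which half of its parent interval $I(v)$ is. This takes $O(N\log L)$ bits.

The total is $O(JN\Delta)=O(Jm)$.

It remains to recover $I(v)$. If it is the whole range, its length says so. Otherwise let $I'$ be its parent interval, in which $v$ is $j$-crowded for every $j$. Put $v_0=v$ and $v_j=g_j(v_{j-1})$. We show by induction that each $v_j$ is defined and lies in $I'$.

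By (2), the vertex $v_{j-1}$ is within $\sum_{i<j}4r_i\le r_j$ arcs of $v$. Hence $\Gamma(v_{j-1},2r_j)$ contains $\Gamma(v,r_j)$, and so contains at least $M_j$ vertices of $I'$. It follows that $K_j(v_{j-1})$ exists and is contained in $I'$. By (2), $v_j\in I'$.

Thus $I'$ is the interval of the stated length that contains the stated rank of $v_J$. ∎

## 7 Dijkstra's Algorithm with Prediction

### 7.1 A high-level view

The algorithm keeps a sorted list of *landmarks*, which are current or former labels. Initially the list contains the trivial path and a sentinel $\infty$, with $\operatorname{pos}(\infty)=\infty$. We write $\theta^+$ for the successor of $\theta$ in the list.

One landmark $C$ is the *clock*. Initially it is the trivial path. We write $t=\operatorname{pos}(C)$.

Each item $u$ has two landmarks, its *wake bound* $a(u)$ and its *lower bound* $b(u)$. A new item gets $a(u)=b(u)=C$. The algorithm maintains the invariant

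$$P_v\succeq C\ \text{ for every unfinished } v,\qquad C\preceq a(u)\preceq b(u)\preceq\ell(u)\ \text{ for every item } u.\tag{3}$$

In particular, every unfinished vertex has rank at least $t$.

An item is *awake* if $a(u)=C$. It is *exact* if its label is a landmark, and in that case $a(u)=b(u)=\ell(u)$. The clock advances only when no item is awake.

If an awake item probably has its window in the future, the algorithm tries to raise its wake bound. Otherwise it tries to finish the item by a local search. The lower bounds tell the search which nearby items it can ignore.

### 7.2 Probes

A *probe* of a non-exact item $u$ at a landmark $\theta$ first compares $\ell(u)$ with $\theta$. If $\ell(u)\prec\theta$, the probe is *early* and changes nothing. Otherwise it compares $\ell(u)$ with $\theta^+$.

- If $\ell(u)\prec\theta^+$, then $\ell(u)$ is inserted as a landmark and $u$ becomes exact.
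- If $\ell(u)\succ\theta^+$, an *$a$-probe* raises both bounds to at least $\theta^+$, while a *$b$-probe* raises only $b(u)$.

The *basic advice* starts with the encoding of Lemma 6.1, padded to a fixed length. Whenever a landmark $\theta$ is inserted, the advice is extended by its *block index* $\lfloor\operatorname{pos}(\theta)/B\rfloor$.

Two bits say whether this index equals that of the landmark's predecessor, that of its successor, or neither. In the last case we write the index out. It is then a value that no landmark had before, so this happens at most $N/B+1$ times. If the run creates $X$ items, the basic advice has length

$$O(Jm+X).\tag{4}$$

For every landmark $\theta$ and every multiple $\sigma$ of $B$, this advice determines whether $\operatorname{pos}(\theta)<\sigma$.

**Lemma 7.1.** *Let $u$ be an item and let $h$ be $a$ or $b$. Consider any advice that includes the basic advice. Suppose that it determines an event $A$ of probability at least $p>0$, and a multiple $\sigma$ of $B$, such that on $A$,*

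$$\operatorname{pos}(h(u))<\sigma\le\operatorname{rank}(u).$$

*Call an $h$-probe of $u$ successful if $A$ holds and the probe raises $\operatorname{pos}(h(u))$ to at least $\sigma$. Then there is a landmark $\theta\succeq h(u)$ at which the probability of success plus the gain of the probe's first comparison is at least $p/16$.*

*Proof.* The hypothesis implies that $u$ is not exact. On $A$, let $\theta_\sigma$ be the last landmark with position less than $\sigma$. Then $\theta_\sigma\succeq h(u)$.

Choose $\theta$ to be a median of $\theta_\sigma$ conditioned on $A$. The events

$$A_-=A\cap\{\theta_\sigma\preceq\theta\},\qquad A_+=A\cap\{\theta_\sigma\succeq\theta\}$$

are determined by the advice, and each has probability at least $p/2$.

On $A_-$, a probe that is not early succeeds. If this has probability at least $1/2$ given $A_-$, the success probability is at least $p/4$, and we are done.

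Otherwise the probe is early with probability more than $1/2$ given $A_-$. On $A_+$ it is never early, because

$$\operatorname{pos}(\theta)<\sigma\le\operatorname{rank}(u)\le\operatorname{pos}(\ell(u)).$$

So for some $A'\in\{A_-,A_+\}$, conditioning on $A'$ changes the probability of an early probe by at least $1/4$.

The gain is at least $\Pr[A']$ times the relative entropy of the outcome given $A'$ with respect to the unconditioned outcome. By Pinsker's inequality, this is at least $(p/2)\cdot2\cdot(1/4)^2=p/16$. ∎

### 7.3 Barriers

A local search is slowed by nearby items whose lower bounds lie in its window although their vertices come after it. We give each item one threshold that takes it past all such windows.

Let $u$ be an item. For each class $j$, consider the vertices $y\in\Gamma(u,r_{j+1}/2)$ of class $j$ whose windows contain $\operatorname{pos}(a(u))$. Let $I_j^u$ be the largest of their windows, if there is one. The intervals $I_j^u$ share a point, so they are nested.

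The *barrier* $\sigma(u)$ is the end of the largest $I_j^u$ that does not contain $u$. We set $\sigma(u)=0$ if there is no such interval, or if $\operatorname{pos}(a(u))>\operatorname{rank}(u)$. In all cases $\sigma(u)\le\operatorname{rank}(u)$. The item is *blocked* if $\operatorname{pos}(b(u))<\sigma(u)$.

Call a maximal period during which an item keeps the same wake bound a *phase* of the item. The barrier is constant during a phase. The *extended advice* consists of the basic advice and a description of the barrier at the start of each phase.

**Lemma 7.2.** *If there are $Y$ phases, the barriers can be described with at most $2Y+JN$ bits.*

*Proof.* One bit says whether $\operatorname{pos}(a(u))>\operatorname{rank}(u)$. Suppose not.

The basic advice determines the intervals $I_j^u$. List the pairs $(j,I_j^u)$ by decreasing length of the interval, omitting pairs already reported to contain the vertex $u$. Going down the list, write $1$ for each interval that contains $u$. At the first that does not, write $0$ and stop. This determines $\sigma(u)$.

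If $I_j^u$ contains $u$, then it is the largest window that contains $u$ and belongs to a vertex of class $j$ in $\Gamma(u,r_{j+1}/2)$. Indeed, any larger such window would also contain $\operatorname{pos}(a(u))$. This interval depends only on the vertex $u$ and on $j$. Hence at most $JN$ ones are written in the lists in total. ∎

### 7.4 Local searches

Fix an awake item $x$ and a class $j$. Write $r=r_{j+1}$ and $M=M_{j+1}$. Call a vertex $y$, finished or not, *current* if it has class $j$ and $t\in I(y)$.

Suppose that $x$ is current. Let $I^\circ$ be the largest window of a current vertex in $\Gamma(x,r/8)$. Let $I^*$ be the largest window of a current vertex in $\Gamma(x,3r/4)$. Then $I(x)\subseteq I^\circ\subseteq I^*$.

If $I^*=I(y)$ with $y$ as in its definition, then $\Gamma(x,r/4)\subseteq\Gamma(y,r)$. So (1) gives

$$|I^*\cap\Gamma(x,r/4)|<M.\tag{5}$$

Let $S$ consist of the $2M$ items in $\Gamma(x,r/4)$ with the smallest lower bounds, or of all of them if there are fewer. Finding $S$ takes no comparisons, since the landmarks are sorted.

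For an integer $\rho$ with $r/8<\rho\le r/4$, let $E(x,j,\rho)$ be the event that all of the following hold:

- (E1) $x$ is current.
- (E2) Every item $u\in\Gamma(x,r/4)$ with $\operatorname{pos}(b(u))<\operatorname{end}(I^\circ)$ belongs to $S$.
- (E3) No vertex of $I^\circ$ lies in $\Gamma(x,\rho)\setminus\Gamma(x,\rho-1)$.

**Lemma 7.3.** *Suppose that $x$ is awake, that $\Pr[t<\operatorname{start}(I(x))]<1/2$, and that each item is blocked with probability less than $1/(8J)$. Then $\Pr[E(x,j,\rho)]\ge 1/(6J)$ for some $j$ and $\rho$.*

*Proof.* Since $\operatorname{rank}(x)\ge t$, we have $t\in I(x)$ with probability more than $1/2$. Choose $j$ so that (E1) has probability at least $1/(2J)$.

Suppose that (E1) holds and (E2) fails. Then $|S|=2M$, and every $u\in S$ has $\operatorname{pos}(b(u))<\operatorname{end}(I^\circ)$. By (5), more than $M$ of these items lie outside $I^*$. We claim that each such $u$ is blocked.

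As $\operatorname{rank}(u)\ge t\in I^*$, we have

$$t\le\operatorname{pos}(a(u))\le\operatorname{pos}(b(u))<\operatorname{end}(I^\circ)\le\operatorname{end}(I^*)\le\operatorname{rank}(u).$$

Thus $I^\circ$ contains $\operatorname{pos}(a(u))$. The vertex defining $I^\circ$ is within $r/8+r/4<r/2$ arcs of $u$, so $I_j^u\supseteq I^\circ$.

The vertex defining $I_j^u$ is therefore current, and it is within $3r/4$ arcs of $x$. Hence $I_j^u\subseteq I^*$, and $u\notin I_j^u$. It follows that $\sigma(u)\ge\operatorname{end}(I^\circ)>\operatorname{pos}(b(u))$, which proves the claim.

If (E1) held and (E2) failed with probability at least $1/(4J)$, some item of $S$ would be blocked with probability at least $1/(8J)$. So (E1) and (E2) hold together with probability at least $1/(4J)$.

There are $r/8=4M$ choices of $\rho$. By (5), fewer than $M$ of them violate (E3) in any instance satisfying (E1). Some choice therefore gives probability at least $3/(16J)>1/(6J)$. ∎

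Given such $j$ and $\rho$, write $E=E(x,j,\rho)$ and $W=I^\circ\cap\Gamma(x,\rho)$. Both are fixed at the start of the search. The search is *live* if $E$ holds and $W$ has an unfinished vertex. The algorithm does not know whether it is live.

> **Search$(x,j,\rho)$.** Put the items of $S\cap\Gamma(x,\rho)$ into a Fibonacci heap, keyed by label. While the search is live with probability at least $1/(12J)$, delete the minimum item and scan it. For each vertex whose label the scan changes, insert it into the heap or decrease its key.

**Lemma 7.4.** *While a search is live, its heap is nonempty, and its minimum is an unfinished vertex $v\in W$ with label $P_v$.*

*Proof.* By (E3), every vertex of $I^\circ$ adjacent to $W$ belongs to $W$. We show by induction on the scans that the lemma holds together with two statements:

1. Every unfinished $v\in W$ with label $P_v$ is in the heap.
2. Every item in the heap whose label has position less than $\operatorname{end}(I^\circ)$ belongs to $W$.

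The first holds initially by (E2), because such a vertex has $\operatorname{pos}(b(v))\le\operatorname{rank}(v)<\operatorname{end}(I^\circ)$. It persists because every new item enters the heap.

An item as in the second statement has rank at least $t$ and less than $\operatorname{end}(I^\circ)$, so it lies in $I^\circ$. Either it was inserted initially and lies in $\Gamma(x,\rho)$, or it is adjacent to a vertex scanned earlier in this search, which belongs to $W$. In both cases it belongs to $W$.

Now let $v$ be the unfinished vertex of $W$ of least rank. Its parent, if it has one, has smaller rank. If that rank is less than $t$, the parent is finished by (3). Otherwise the parent lies in $I^\circ$, hence in $W$, and is finished by the choice of $v$. By Lemma 3.1 and the first statement, $v$ is in the heap with label $P_v$.

The minimum item $y$ has $\ell(y)\preceq P_v$, so $y\in W$ by the second statement. Since $y$ is unfinished and $P_y\preceq P_v$, we get $y=v$. ∎

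By (5) we have $|W|<M$. Every search therefore stops after at most $M$ scans, since by then it is live with probability zero.

### 7.5 The complete algorithm

While there is an item, Dijkstra with prediction applies the first of the following cases that is possible.

- **Case 1: No item is awake.** Set $C\gets C^+$.
- **Case 2: Some awake item is exact.** Scan it.
- **Case 3: Some awake item $x$ has $t<\operatorname{start}(I(x))$ with probability at least $1/2$.** Do the $a$-probe of $x$ given by Lemma 7.1 for this event, with $\sigma=\operatorname{start}(I(x))$ and the basic advice.
- **Case 4: Some item $u$ is blocked with probability at least $1/(8J)$.** Do the $b$-probe of $u$ given by Lemma 7.1 for this event, with $\sigma=\sigma(u)$ and the extended advice.
- **Case 5: Otherwise.** Choose an awake item $x$, choose $j$ and $\rho$ by Lemma 7.3, and call Search$(x,j,\rho)$.

If a comparison ever has an outcome of probability zero, the algorithm restarts with ordinary Dijkstra. This does not affect its expected cost.

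**Theorem 7.5.** *Dijkstra with prediction terminates and finds a shortest path tree on every instance.*

*Proof.* Probes preserve (3). So do scans, because a new label is a path to an unfinished vertex and is therefore $\succeq C$. In Case 1, every item has a label $\succeq C^+$. By Lemma 3.1 every unfinished $v$ then has $P_v\succeq C^+$, so (3) is preserved. When no item remains, Lemma 3.1 shows that every vertex is finished.

There are finitely many simple paths, so there are finitely many scans, landmarks, clock advances and changes of bounds. Every search scans at least once, since it starts live with probability at least $1/(6J)$.

The only remaining steps are early probes. A probe that was certain to be early would have no gain and no chance of success, contrary to Lemma 7.1. Each early probe therefore shrinks the finite set of possible instances. ∎

## 8 Efficiency of Dijkstra with Prediction

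**Lemma 8.1.** *The expected number of scans is at most $12JN$. The expected number $\mathbb E[X]$ of items is $O(Jm)$.*

*Proof.* In Case 2 the scanned label is $C$, so by (3) the scan finishes its vertex. By Lemma 7.4, a scan in a search finishes its vertex with probability at least $1/(12J)$. A vertex becomes finished only once. Each scan creates at most $\Delta$ items. ∎

**Lemma 8.2.** *The heap operations do $O(J^2m)$ comparisons in expectation.*

*Proof.* Call a search *complete* if its event $E$ holds and it finishes all of $W$. The event $E$ has probability at least $1/(6J)$. The probability that the search stops while it is live is less than $1/(12J)$, by the stopping rule. So each search is complete with probability at least $1/(12J)$.

We claim that at most $N/M_j$ searches with parameter $j$ are complete. Associate with such a search the set $I(x)\cap\Gamma(x,r_j)$, which has at least $M_j$ vertices by (1). It suffices to show that these sets are disjoint.

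Suppose that the sets of two complete searches meet. Let $x$ be the center of the earlier search and $x'$ that of the later one, and use the notation of the earlier search. Then $x'$ is within $2r_j\le r/8$ arcs of $x$, and $I(x)$ and $I(x')$ are nested.

If $I(x')\subseteq I(x)$, then $I(x')\subseteq I^\circ$. Otherwise $t\in I(x')$, so $x'$ is current and again $I(x')\subseteq I^\circ$. Hence $x'\in W$, and the earlier search left $x'$ finished. It cannot later be an item. This proves the claim.

The expected number of searches with parameter $j$ is thus at most $12JN/M_j$. Each starts with at most $2M_{j+1}=2\lambda M_j$ insertions. Summing over $j$ gives $O(J^2\lambda N)=O(J^2m)$ initial insertions.

In a Fibonacci heap, insertions and key decreases take $O(1)$ amortized comparisons, and deleting the minimum takes logarithmically many [FT87]. Our heaps have size $O(M_J\Delta)$, whose logarithm is $O(J\Delta)$. Each scan causes one deletion and at most $\Delta$ other operations, so it costs $O(J\Delta)$ amortized comparisons. Lemma 8.1 completes the proof. ∎

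**Lemma 8.3.** *The expected number of probes is $O(J^2m)$.*

*Proof.* Let $R_a$ and $R_b$ be the numbers of $a$-probes and $b$-probes.

For each $a$-probe, the success probability plus the gain about the basic advice is at least $1/32$. An item has at most one successful $a$-probe, because its window is fixed and its wake bound never decreases. By Lemma 4.2, (4) and Lemma 8.1,

$$\mathbb E[R_a]\le 32\big(\mathbb E[X]+O(Jm+\mathbb E[X])\big)=O(Jm).$$

A phase starts only when an item is created, receives an $a$-probe, or becomes exact. The number of phases is therefore $Y\le 2X+R_a$, and $\mathbb E[Y]=O(Jm)$. By (4) and Lemma 7.2, the extended advice has expected length $O(Jm)$.

For each $b$-probe, the success probability plus the gain about the extended advice is at least $1/(128J)$. At most one successful $b$-probe starts in each phase, because the barrier is fixed during the phase and the lower bound never decreases. By Lemma 4.2,

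$$\mathbb E[R_b]\le128J\big(\mathbb E[Y]+O(Jm)\big)=O(J^2m).\qquad∎$$

These bounds give the main result.

**Theorem 8.4.** *For every directed graph there is a randomized algorithm that always finds a shortest path tree and, for every choice of non-negative real arc lengths, does*

$$O\!\left(m\Big(1+\frac{\log\log n}{\log(2+m/n)}\Big)^{2}\right)$$

*comparisons in expectation. Each comparison is between the lengths of two walks from the source. The same holds for time-dependent networks. In particular, $O(m+n\log^\varepsilon n)$ comparisons suffice for every fixed $\varepsilon>0$.*

*Proof.* A scan does at most $\Delta$ comparisons outside the heap, and a probe does at most two. By Theorem 7.5 and Lemmas 8.1–8.3, Dijkstra with prediction is correct and does $O(J^2m)$ comparisons in expectation. The constant does not depend on the distribution, so Lemma 4.1 applies.

For the last claim, if $m\ge n\log^{\varepsilon/2}n$, then $J=O(1+1/\varepsilon)$. Otherwise $J^2m=O(m(\log\log n)^2)=O(n\log^\varepsilon n)$. ∎

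**Corollary 8.5.** *Fix $\varepsilon>0$. Every directed graph with $m'\ge \max\{3n,\;n\log^\varepsilon n\}$ useful arcs has $\mathrm{OPT}(G)=\Theta(m')$, and one algorithm is universally optimal on all such graphs. On every graph with $m'\ge3n$, its cost is within a factor $O((\log\log n)^2)$ of $\mathrm{OPT}(G)$.*

*Proof.* Delete the arcs that are not useful, and combine Theorems 8.4 and 5.2. The optimal mixed strategy in Lemma 4.1 can be computed from the graph by solving a finite linear program, without examining any length. ∎

## 9 Remarks

On the graphs covered by the first part of Corollary 8.5, finding a shortest path tree takes no more comparisons than verifying one, up to a constant factor. The algorithm also uses little arithmetic. Every compared value is a label or a label extended by one arc, so the number of additions is at most the number of arcs examined during scans.

Whether $O(m)$ comparisons suffice when $m=O(n)$ remains open. Our two factors of $J$ have separate causes. The description of the windows has $J$ levels of centers, and a local search must guess one of $J$ classes.

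We also do not know how to obtain a running time near our bound. The algorithm relies on the part of the graph it has not yet reached, through conditional probabilities that we do not know how to compute quickly. Theorem 8.4 does show that counting comparisons cannot prove the current $m\sqrt{\log n}$ running times optimal.
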